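\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath,amsthm,mathrsfs}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Hy}{\mathbf{H}}
\newcommand{\Ha}{\mathscr{H}}
\newcommand{\ra}{\rightarrow}
\newcommand{\diam}{\operatorname{diam}}
\newcommand{\dist}{\operatorname{dist}}
\renewcommand{\epsilon}{\varepsilon}
\renewcommand{\phi}{\varphi}
\newcommand{\pf}{\noindent {\em Proof: }}
\newcommand{\done}{\hfill$\square$\medskip}

\newtheorem{Pro}{Proposition}[section]
\newtheorem{Lem}[Pro]{Lemma}
\newtheorem{Thm}[Pro]{Theorem}
\newtheorem{Cor}[Pro]{Corollary}
\newtheorem{Def}[Pro]{Definition}
\newtheorem{MThm}{Theorem}
\renewcommand{\theMThm}{\Alph{MThm}}

\begin{document}

\title[Sphere packings and rectifiability]{Sphere packings of amenable
groups and rectifiability in the critical dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

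\begin{abstract}
We determine which finitely generated amenable groups are
quasi-isometric to a bounded degree tangency graph of balls in $\R^d$.
They are the groups of polynomial growth of degree less than $d$ and
the groups which are virtually $\Z^d$. In particular, no Cayley graph
of the discrete Heisenberg group can be sphere packed in $\R^4$, which
settles a problem of Benjamini and Curien. First, we show that a
packing in the critical dimension produces a set of positive measure
which is rectifiable, in the sense of Pauls, with respect to the
asymptotic cone of the group. Second, we prove a version of Assouad's
theorem for maps of bounded multiplicity in which the dimension of the
target is sharp. Third, we apply both results to regular maps between
rank one symmetric spaces. For example, the complex hyperbolic plane
admits a regular map to real hyperbolic $n$-space if and only if
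$n\ge 6$.
\end{abstract}

\maketitle

\section{Introduction}

A sphere packing in $\R^d$ is a family of closed round balls, of
arbitrary radii, with disjoint interiors. Its tangency graph records
which of the balls touch. In the plane, Koebe's theorem identifies the
finite tangency graphs with the finite planar graphs. When $d\ge3$ one
has instead a collection of necessary conditions, each of which says
that a tangency graph is at most $d$-dimensional in some sense. Miller,
Teng, Thurston and Vavasis (\cite{MTTV}) found small separators in such
graphs. Benjamini and Schramm (\cite{BS}) used nonlinear potential
theory to show, among other things, that $\Z^{d+1}$ cannot be packed in
$\R^d$. For later developments see \cite{BC}, \cite{Lee} and
\cite{PansuLS}.

These conditions do not distinguish $\Z^d$ from the other nilpotent
groups whose growth has degree $d$. The first such group is the
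discrete Heisenberg group, which has degree four. Benjamini and Curien
(\cite{BC}) asked for a proof that its Cayley graph cannot be packed
even though it is $4$-parabolic. In this paper, we find the missing
obstruction, and we show that for amenable groups there is no other.

The same difficulty arises for regular maps. Following \cite{BST}, a
map from the vertices of a bounded degree graph to a metric space is
{\em regular} if it is Lipschitz and the preimages of unit balls have
bounded cardinality. A regular map from a group or a symmetric space
means one from a bounded degree graph quasi-isometric to it. Coarse
embeddings give examples. The separation profile of \cite{BST} and the
Poincar\'e profiles of Hume, Mackay and Tessera (\cite{HMT}) obstruct
regular maps, but for nilpotent groups they too depend only on the
degree of growth. Our main result treats both problems.

\begin{MThm}\label{thmA}
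Let $\Gamma$ be an infinite, finitely generated, amenable group and let
$d\ge2$. The following are equivalent.
\begin{enumerate}
\item Some bounded degree graph quasi-isometric to $\Gamma$ is the
tangency graph of a sphere packing in $\R^d$.
\item There is a regular map from $\Gamma$ to the real hyperbolic space
$\Hy^{d+1}_\R$.
\item There is an injective Lipschitz map from $\Gamma$ to $\Z^d$.
\item Either $\Gamma$ has polynomial growth of degree less than $d$, or
$\Gamma$ is virtually $\Z^d$.
\end{enumerate}
If these conditions fail, then every Cayley graph of $\Gamma$ has a
finite subgraph which is not contained in the tangency graph of any
sphere packing in $\R^d$.
\end{MThm}

Thus no Cayley graph of the Heisenberg group can be packed in $\R^4$,
while a graph quasi-isometric to it can be packed in $\R^5$. We also
show that the Cayley graph itself can be packed in some larger
dimension (proposition \ref{exact}).

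The obstruction comes from the notion of rectifiability introduced by
Pauls in \cite{Pauls}. Given Carnot groups $N$ and $M$, a subset of $M$
is $N$-rectifiable if, up to a null set, it is covered by a Lipschitz
image of a subset of $N$. Pauls showed that such a set, if it is not
null, has copies of $N$ as its approximate tangent cones. We will
extract a rectifiable set from a packing. The argument works in any
Carnot group $M$, it allows the balls to be replaced by uniformly fat
sets (definition \ref{fat}), and it applies to regular maps into the
solvable group $X_M=M\rtimes\R$ obtained by adjoining the dilations to
$M$.

\begin{MThm}\label{thmB}
Let $\Gamma$ be an infinite, finitely generated, amenable group and let
$M$ be a Carnot group of Hausdorff dimension $P\ge2$. Suppose a Cayley
graph of $\Gamma$ has a fat packing in $M$ or a regular map to $X_M$.
Then $\Gamma$ has polynomial growth of degree at most $P$. If the degree
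equals $P$, the asymptotic cone of $\Gamma$ is isomorphic to $M$.
\end{MThm}

The new assertion here is the last one. Bounds on the degree of growth
of this kind appear in \cite{BS}, \cite{BC}, \cite{PansuLS}, \cite{HMT}
and \cite{Tessera}. The closest earlier result on the case of equality
is due to Cohen and Pengitore (\cite{CP}). They prove that an injective
Lipschitz map between nilpotent groups of the same growth forces the
asymptotic cones to be isomorphic, which covers packings by congruent
balls. For a general packing the radii need not be comparable, even for
neighboring balls, and the rescaled maps are not equicontinuous. We
obtain a Lipschitz limit only on a compact set of positive measure.
This is exactly the generality which Pauls's theory allows.

To construct packings below the critical dimension, we prove the
following. A set is $r$-separated if its distinct points are at
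distance at least $r$.

\begin{MThm}\label{thmC}
Let $(Z,\rho)$ be a countable metric space in which, for all
$0<r\le R$, an $r$-separated subset of a ball of radius $R$ has at most
$A(R/r)^Q$ points. Let $d>Q$ be an integer and let $Q/d<\alpha<1$. Then
there are a map $f:Z\ra\R^d$ and a constant $L=L(A,Q,d,\alpha)$ such
that
\begin{itemize}
\item $|f(x)-f(x')|\le L\rho(x,x')^\alpha$ for all $x,x'\in Z$,
\item for every $r>0$, at most $L$ points of an $r$-separated set are
mapped into any one open ball of radius $r^\alpha$.
\end{itemize}
\end{MThm}

In the language of David and Semmes (\cite{DS}), $f$ is a regular
mapping of the snowflake $(Z,\rho^\alpha)$. Assouad's theorem
(\cite{Assouad}) gives a biLipschitz embedding of the snowflake in some
Euclidean space, and the dimension can be taken proportional to the
logarithm of the doubling constant when $\alpha>1/2$ (\cite{NN}, see
also \cite{GKL}). For injective Lipschitz maps of graphs to $\Z^d$, see
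Krauthgamer and Lee (\cite{KL}). The point of theorem \ref{thmC} is
that every $d>Q$ suffices.

Finally, we consider the rank one symmetric spaces
$X=\Hy^n_{\mathbb K}$, $n\ge2$. We write $Q(X)=k(n+1)-2$, where
$k=\dim_\R\mathbb K$, for the conformal dimension of the boundary. It
is known that $Q$ cannot decrease under regular maps (\cite{HMT}, see
also \cite{PansuLS}). We decide the case of equality and, for real
hyperbolic targets, the question of existence.

\begin{MThm}\label{thmD}
Let $X$ and $Y$ be rank one symmetric spaces of noncompact type.
\begin{enumerate}
\item If $Q(X)\ge Q(Y)\ge2$ and there is a regular map from $X$ to $Y$,
then $X$ and $Y$ are homothetic.
\item For $d\ge2$, there is a regular map from $X$ to $\Hy^{d+1}_\R$ if
and only if $Q(X)<d$ or $X=\Hy^{d+1}_\R$.
\end{enumerate}
\end{MThm}

For instance, $\Hy^n_\C$ has no coarse embedding in $\Hy^{2n+1}_\R$.

Besides \cite{Pauls}, the proofs borrow from several sources. The
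choice of scale in a packing and the resulting separators follow the
geometric method of \cite{MTTV}. The restriction to a set on which a
maximal function is bounded is a standard device from the theory of
Sobolev spaces (\cite{HK}). For theorem \ref{thmC}, we put random
coefficients in Assouad's series and apply the Lov\'asz local lemma, as
is done in \cite{GKL}, \cite{KL} and \cite{NN}. We estimate the
probability that many points collide, in the manner of Berman's local
nondeterminism (\cite{Berman}), and this gives the sharp dimension.

Section 2 collects the facts we need about Carnot groups and nilpotent
groups. Section 3 introduces a class of maps which covers both packings
and regular maps to $X_M$. Sections 4 and 5 prove theorem \ref{thmB},
section 6 proves theorem \ref{thmC}, and section 7 deduces theorems
\ref{thmA} and \ref{thmD}.

\section{Background results for nilpotent groups}

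Graphs are simple and have bounded degree. Balls are closed unless we
say otherwise, $|A|$ is the cardinality of a finite set $A$, and $o$ is
the identity element of a group.

\subsection{Carnot groups and rectifiability}
A Carnot group $M$ is a simply connected nilpotent Lie group whose Lie
algebra has a grading $\mathcal V_1\oplus\dots\oplus\mathcal V_l$
generated by $\mathcal V_1$. It carries a left invariant
Carnot-Carath\'eodory metric $d_M$ and automorphisms $h_t$ which
multiply distances by $t$. Its Hausdorff dimension is
$P=\sum i\dim\mathcal V_i$. We normalize the Haar measure $\mu$, which
is a multiple of $\Ha^P$, so that
\[\mu(B_M(y,r))=r^P.\]
For $S\subset M$, we write $S^s$ for the closed $s$-neighborhood of
$S$.

The next theorem combines the differentiability theorem of Pansu
(\cite{Pansu}), as extended to measurable domains by Vodopyanov and
Ukhlov and by Magnani, with the area formula. See sections 2 and 3 of
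\cite{Pauls}, and \cite{Magnani}.

\begin{Thm}\label{sard}
Let $N$ and $M$ be Carnot groups, let $Q$ be the Hausdorff dimension of
$N$, and let $f:U\ra M$ be a Lipschitz map on a measurable set
$U\subset N$. At almost every point of $U$, $f$ has a Pansu
differential, which is a homomorphism $N\ra M$ commuting with the
dilations. The points at which the differential fails to exist or fails
to be injective are mapped to a set of $\Ha^Q$-measure zero.
\end{Thm}

\begin{Cor}\label{iso}
Suppose $N$ and $M$ have the same Hausdorff dimension. If some compact
subset of $N$ has a Lipschitz image of positive measure in $M$, then
$N$ is isomorphic to $M$.
\end{Cor}

\pf By theorem \ref{sard}, there is an injective homomorphism which
maps each layer of $N$ into the corresponding layer of $M$. The sums
$\sum i\dim\mathcal V_i$ agree for the two groups, so it is onto. \done

We let $X_M$ be the set $M\times(0,\infty)$ with the group law
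$(x,r)(x',r')=(x\,h_rx',rr')$ and a left invariant Riemannian metric.
Thus $X_{\R^d}$ is the upper half space model of $\Hy^{d+1}_\R$. By the
Iwasawa decomposition, $X=\Hy^n_{\mathbb K}$ is biLipschitz to $X_N$
for a Carnot group $N$ with layers of dimensions $k(n-1)$ and $k-1$.
This group contains a lattice, has Hausdorff dimension $Q(X)$, and
determines $k$ and $n$.

\subsection{Groups of polynomial growth}
By Gromov's theorem (\cite{Gromov}), a finitely generated group of
polynomial growth has a torsion free nilpotent subgroup of finite index.
Let $\Gamma$ be an infinite, finitely generated, torsion free nilpotent
group with a word metric $d_\Gamma$. There is an integer $Q$, the degree
of growth, such that $|B_\Gamma(o,r)|$ is comparable to $r^Q$ for
$r\ge1$. Let $N$ be the Carnot group obtained by grading the Malcev
completion of $\Gamma$ by its lower central series. It has Hausdorff
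dimension $Q$, and it is abelian only if $\Gamma$ is. If $\Gamma$ is a
lattice in a Carnot group, then $N$ is that group. We call $N$ the
asymptotic cone of $\Gamma$, in view of the following theorem of Pansu
(\cite{PansuCone}).

\begin{Thm}\label{cone}
As $R\ra\infty$, the spaces $(\Gamma,d_\Gamma/R,o)$ converge in the
pointed Gromov-Hausdorff sense to $(N,d_\infty,o)$, where $d_\infty$ is
a metric biLipschitz equivalent to $d_N$.
\end{Thm}

For $g:\Gamma\ra[0,\infty)$, let $g^*(v)$ be the supremum over $r\ge0$
of the average of $g$ on $B_\Gamma(v,r)$. Then $g\le g^*$. Since
counting measure is doubling, we have the Hardy-Littlewood inequality
\begin{equation}\label{HL}
|\{g^*>\lambda\}|\le \frac C\lambda\sum_\Gamma g .
\end{equation}
The following estimates are standard (\cite{CSC}, \cite{HK}). We give
the proof because we need them for pseudometrics.

\begin{Lem}\label{poincare}
Let $R\ge1$ be an integer and let $\rho$ be a pseudometric on
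$B_\Gamma(o,100R)$. Suppose $\rho(v,w)\le g(v)$ whenever $v$ and $w$
are adjacent vertices of this ball. Then, with $C$ depending only on
$(\Gamma,d_\Gamma)$:
\begin{enumerate}
\item If $r\ge1$ is an integer and
$B_\Gamma(z,3r)\subset B_\Gamma(o,100R)$, then
\[\sum_{v,w\in B_\Gamma(z,r)}\rho(v,w)\le
Cr^{Q+1}\sum_{B_\Gamma(z,3r)}g .\]
\item For $v,w\in B_\Gamma(o,3R)$, we have
$\rho(v,w)\le C\,d_\Gamma(v,w)\,(g^*(v)+g^*(w))$.
\end{enumerate}
\end{Lem}

\pf Write $a\in B_\Gamma(o,2r)$ as a word $s_1\cdots s_n$ in the
generators with $n\le2r$. For $v\in B_\Gamma(z,r)$, we have
$\rho(v,va)\le\sum_{i=0}^{n-1}g(vs_1\cdots s_i)$. The sum of this over
$v$ is at most $2r\sum_{B_\Gamma(z,3r)}g$. Summing over $a$ gives (1).

Let $\bar\rho(A,A')$ be the average of $\rho$ over $A\times A'$. It
satisfies the triangle inequality. By (1), if $A$ and $A'$ each fill a
definite fraction of $B_\Gamma(z,r)$, then
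$\bar\rho(A,A')\le Crg^*(z)$. Given $v\ne w$, let $j\ge0$ be least with
$2^j\ge d_\Gamma(v,w)$, and apply this to consecutive members of the
chain
\[\{v\},\ B_\Gamma(v,1),\ B_\Gamma(v,2),\dots,B_\Gamma(v,2^{j+1}),\
B_\Gamma(w,2^j),\dots,B_\Gamma(w,1),\ \{w\}.\]
Since $2^j<12R$, the tripled balls lie in $B_\Gamma(o,100R)$. Summing
two geometric series gives (2). \done

\section{Sparse maps}

In this section and the next, $M$ is a Carnot group of Hausdorff
dimension $P\ge2$. Let $f$ map the vertices of a graph to $M$. The
{\em length} of an edge $e=vw$ is $\ell(e)=d_M(f(v),f(w))$. We say $e$
{\em touches} $S\subset M$ if $f(v)$ or $f(w)$ lies in $S$.

\begin{Def}
The map $f$ is {\bf $K$-sparse} if it is at most $K$-to-one and if, for
every $s>0$, each ball of radius $s$ is touched by at most $K$ edges of
length at least $s$. A graph $G$ is {\bf sparse over $M$} if, for some
$K$, every finite subgraph of $G$ has a $K$-sparse map to $M$.
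\end{Def}

Note that a $K$-sparse map remains $K$-sparse after composition with a
left translation or a dilation of $M$.

\subsection{Sources of sparse maps}
We use a form of Schramm's notion of fatness (\cite{Schramm}).

\begin{Def}\label{fat}
A compact set $D\subset M$ of positive diameter is {\bf $\tau$-fat} if
$\mu(D\cap B_M(y,s))\ge\tau s^P$ whenever $y\in D$ and
$0<s\le\diam D$. A {\bf fat packing} of a graph $G$ assigns to each
vertex $v$ a $\tau$-fat set $D_v$, with $\tau>0$ independent of $v$, so
that $\mu(D_v\cap D_w)=0$ for $v\neq w$ and $D_v\cap D_w\ne\emptyset$
for each edge $vw$.
\end{Def}

Round balls in $\R^d$ are $2^{-d}$-fat. Hence every subgraph of a
tangency graph in $\R^d$ has a fat packing with $\tau=2^{-d}$.

\begin{Lem}\label{packing}
A graph of degree at most $\Delta$ with a fat packing in $M$ has a
$K$-sparse map to $M$, where $K$ depends only on $\Delta$, $\tau$ and
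$P$.
\end{Lem}

\pf Pick $f(v)\in D_v$. Fix $y$ and $s$. Call $v$ large if
$\diam D_v\ge s/2$ and $D_v$ meets $B_M(y,3s/2)$. For such a vertex,
$\mu(D_v\cap B_M(y,2s))\ge\tau(s/2)^P$. So there are at most $4^P/\tau$
large vertices. Letting $s\ra0$, we see that $f$ is at most
$4^P/\tau$-to-one.

Now suppose $f(v)\in B_M(y,s)$ and the edge $vw$ has length at least
$s$. Then $\diam D_v+\diam D_w\ge s$. If $v$ is not large, then
$\diam D_v<s/2$, so $D_v\subset B_M(y,3s/2)$ and $w$ is large. Thus
there are at most $4^P\Delta/\tau$ such edges. \done

A point $(x,r)$ of $X_M$ may be pictured as the ball $B_M(x,r)$. The
balls given by a regular map can be nested to any depth, so their
centers need not define a sparse map. We correct this by moving the
centers.

\begin{Lem}\label{hyperbolic}
A graph with a regular map to $X_M$ is sparse over $M$.
\end{Lem}

\pf Write the map as $v\mapsto(x_v,r_v)$. By left invariance, there are
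constants $L$ and $K_0$ with two properties. First, for adjacent $v$
and $w$,
\[ r_w\le Lr_v \quad\text{and}\quad d_M(x_v,x_w)\le Lr_v .\]
Second, for all $y$ and $s$, at most $K_0$ vertices are mapped into
$B_M(y,4s)\times[s,2s]$. Fix $\epsilon\in(0,1)$ so small that
\[ n(\epsilon)\,\epsilon^P<1,\qquad\text{where }
n(\epsilon)=1+K_0\bigl(1+\log_2(4/\epsilon)\bigr).\]

Order the vertices of a finite subgraph so that $r_v$ is nonincreasing.
We choose in turn points $f(v)\in B_M(x_v,r_v)$ such that
$d_M(f(u),f(v))>\epsilon r_v$ for all $u$ preceding $v$. To see that
this is possible, we count the earlier vertices $u$ with
$f(u)\in B_M(x_v,2r_v)$, as the others impose no restriction. At most
one of them has $r_u\ge4r_v/\epsilon$, since the images of two would be
more than $4r_v$ apart. Each of the rest has $r_u\in[s,2s]$ for some
$s=2^ir_v$ with $0\le i\le\log_2(4/\epsilon)$, and then
$d_M(x_u,x_v)\le r_u+2r_v\le4s$. So there are at most $n(\epsilon)$ in
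all. The balls of radius $\epsilon r_v$ about their images have total
measure less than $r_v^P$, and so do not cover $B_M(x_v,r_v)$.

The resulting map satisfies
$d_M(f(u),f(v))>\epsilon\min(r_u,r_v)$ for $u\ne v$. An edge at $v$ has
length at most $(1+2L)r_v$. Hence the endpoints of the edges of length
at least $s$ have distinct, $\epsilon s/(1+2L)$-separated images. A
ball of radius $s$ contains boundedly many such points. \done

\begin{Lem}\label{compose}
If $\phi:G'\ra G$ is a regular map of graphs and $G$ is sparse over
$M$, then $G'$ is sparse over $M$.
\end{Lem}

\pf Let $F'$ be a finite subgraph of $G'$. For each edge $vw$ of $F'$,
join $\phi(v)$ to $\phi(w)$ by a path with at most $L$ edges, where
$L\ge1$ is a Lipschitz constant for $\phi$. Let $f$ be a $K$-sparse map
on a finite subgraph $F$ containing $\phi(F')$ and these paths. Clearly
$f\circ\phi$ has bounded multiplicity.

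Suppose that, for $f\circ\phi$, the edge $vw$ has length at least $s$
and $f(\phi(v))\in B_M(y,s)$. The path from $\phi(v)$ to $\phi(w)$ has
a first edge of length at least $s/L$, and this edge touches
$B_M(y,2s)$. Covering $B_M(y,2s)$ by balls of radius $s/L$, we see that
$F$ has boundedly many such edges. Each of them is within distance $L$
of $\phi(v)$ for boundedly many $v$. \done

In particular, sparseness over $M$ is invariant under quasi-isometry,
and we may speak of a finitely generated group being sparse over $M$.

\subsection{Counting edges}

\begin{Lem}\label{count}
Let $f$ be a $K$-sparse map from a finite graph to $M$.
\begin{enumerate}
\item A bounded set $S\subset M$ is touched by at most
$K(2/s)^P\mu(S^s)$ edges of length at least $s$.
\item If $\mathcal E$ is a set of edges which touch $B_M(y,t)$, then
\[\sum_{e\in\mathcal E}\min(\ell(e),t)\le
C(K,P)\,t\,|\mathcal E|^{1-1/P}.\]
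\end{enumerate}
\end{Lem}

\pf Take a maximal subset of $S$ whose points are more than $s$ apart.
The balls of radius $s$ about these points cover $S$, and the balls of
radius $s/2$ are disjoint and lie in $S^s$. This gives (1). By (1), the
sum in (2) is
\[\int_0^t|\{e\in\mathcal E\mid\ell(e)\ge s\}|\,ds\le
\int_0^\infty\min\bigl(|\mathcal E|,K(4t/s)^P\bigr)\,ds
=\frac{4PK^{1/P}}{P-1}\,t\,|\mathcal E|^{1-1/P}.\]
\done

The next lemma selects a location and a scale at which a map is far
from constant.

\begin{Lem}\label{scale}
There is $\theta=\theta(M)\in(0,\frac12]$ with the following property.
If $A$ is a finite set with $\theta|A|>K$ and $f:A\ra M$ is at most
$K$-to-one, then there are $y\in M$ and $t>0$ such that
\[|f^{-1}(B_M(y,t))|\ge\theta|A|\quad\text{and}\quad
|f^{-1}(B_M(y,2t))|\le\tfrac12|A|.\]
\end{Lem}

\pf Choose $n$ so that each ball of radius $2t$ is covered by $n$ balls
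of radius $t/2$, and let $\theta=1/(2n)$. Let $t_0$ be the infimum of
the radii of balls whose preimage has at least $\theta|A|$ points. Then
$t_0>0$ because $\theta|A|>K$. Take such a ball with radius $t<2t_0$.
The preimage of any ball of radius $t/2$ has fewer than $\theta|A|$
points, and the second inequality follows. \done

\section{Growth of amenable groups}

Here we prove the first half of theorem \ref{thmB}. The argument
combines the separators of \cite{MTTV} with the isoperimetric
inequality of Coulhon and Saloff-Coste (\cite{CSC}). Compare
\cite{Tessera}.

\begin{Pro}\label{growth}
An infinite, finitely generated, amenable group $\Gamma$ which is
sparse over $M$ has polynomial growth of degree at most $P$.
\end{Pro}

\pf Let $F\subset\Gamma$ be finite with $\theta|F|>K$, and let $f$ be a
$K$-sparse map on the subgraph which $F$ induces in a Cayley graph.
Take $y$ and $t$ from lemma \ref{scale}. For each $r\in[t,2t]$, the set
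$f^{-1}(B_M(y,r))$ and its complement divide $F$ into two parts of size
at most $(1-\theta)|F|$. An edge $e$ joins the two parts only if it
touches $B_M(y,2t)$, and only for a set of $r$ of length at most
$\min(\ell(e),t)$. By lemma \ref{count}(2), there is an $r$ for which
at most $C|F|^{1-1/P}$ edges join the two parts.

Write $\partial A$ for the set of edges of the Cayley graph with
exactly one endpoint in $A$. Fix an integer $n>K/\theta$. By
amenability, there is a finite nonempty $F$ with
$|\partial F|\le n^{-1/P}|F|$. Divide $F$ repeatedly as above until
every piece has at most $n$ points. When a piece $F'$ is divided,
charge $C|F'|^{-1/P}$ to each of its vertices. The divided pieces which
contain a given vertex have geometrically decreasing sizes, all greater
than $n$. Each vertex is therefore charged at most $C'n^{-1/P}$, and at
most $C'n^{-1/P}|F|$ edges are cut in all. It follows that one of the
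final pieces $A$ satisfies
\[ |A|\le n \quad\text{and}\quad |\partial A|\le(2C'+1)n^{-1/P}|A|.\]

Suppose $|B_\Gamma(o,r)|\ge2n$. The average of $|Aa\setminus A|$ over
$a\in B_\Gamma(o,r)$ is at least $|A|/2$, while each term is at most
$r|\partial A|$. Hence $n^{1/P}\le2(2C'+1)r$. As this holds for every
integer $n$ with $K/\theta<n\le|B_\Gamma(o,r)|/2$, we conclude that
$|B_\Gamma(o,r)|\le C''r^P$ for $r\ge1$. \done

\section{Rectifiability in the critical dimension}

We now come to the main step.

\begin{Thm}\label{rect}
Let $\Gamma$ be a finitely generated, torsion free nilpotent group with
degree of growth $Q\ge2$ and asymptotic cone $N$. Suppose $\Gamma$ is
sparse over a Carnot group $M$ of Hausdorff dimension $Q$. Then there
are a compact set $U\subset N$ and a Lipschitz map $f:U\ra M$ with
$\mu(f(U))>0$. In other words, $M$ contains an $N$-rectifiable set of
positive measure.
\end{Thm}

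\pf Let $R$ be a large integer, let $F$ be the subgraph induced on
$B_\Gamma(o,100R)$, and let $f_R$ be a $K$-sparse map from $F$ to $M$.
All constants below are positive and independent of $R$. We will find a
definite fraction of the vertices on which $f_R$ has Lipschitz constant
of order $1/R$ and at which some edge has length at least of order
$1/R$. The first property gives a limit, and the second keeps its image
from collapsing.

\medskip\noindent
{\em Step 1: Normalization.} Apply lemma \ref{scale} to
$B_\Gamma(o,R)$. After a left translation and a dilation, we may assume
that $y=o$ and $t=1$. For vertices $v,w$ of $F$, set
\begin{align*}
\psi(v)&=\max\bigl(0,\,2-d_M(o,f_R(v))\bigr),\\
\rho(v,w)&=\min\bigl(d_M(f_R(v),f_R(w)),\ \psi(v)+\psi(w)\bigr).
\end{align*}
This measures distance after collapsing the exterior of $B_M(o,2)$ to a
point. Since $\psi\ge0$ and
$|\psi(v)-\psi(w)|\le d_M(f_R(v),f_R(w))$, the function $\rho$ is a
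pseudometric, and $|\psi(v)-\psi(w)|\le\rho(v,w)$. Let $g(v)$ be the
maximum of $\rho(v,w)$ over the neighbors $w$ of $v$ in $F$, and let
$g=0$ outside $F$.

An edge $e=vw$ with $\rho(v,w)>0$ touches $B_M(o,2)$, and it satisfies
$\rho(v,w)\le\min(\ell(e),4)$. Given a set $A$ of vertices, choose for
each $v\in A$ with $g(v)>0$ an edge which realizes $g(v)$. No edge is
chosen more than twice, so lemma \ref{count}(2) with $t=4$ gives
\begin{equation}\label{upper}
\sum_Ag\le C|A|^{1-1/Q}.
\end{equation}
In particular, $\sum_\Gamma g\le CR^{Q-1}$.

On the other hand, $\rho(v,w)\ge1$ if $f_R(v)\in B_M(o,1)$ and
$f_R(w)\notin B_M(o,2)$. By our normalization, this holds for a
fraction at least $\theta/2$ of the ordered pairs of points of
$B_\Gamma(o,R)$. Lemma \ref{poincare}(1) then gives
\begin{equation}\label{lower}
\sum_{B_\Gamma(o,3R)}g\ge cR^{Q-1}.
\end{equation}

\medskip\noindent
{\em Step 2: Vertices at which $g$ is comparable to $1/R$.} Let
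\[A_1=\{v\in B_\Gamma(o,3R)\mid g(v)\ge\delta/R\}.\]
The other vertices contribute at most $C\delta R^{Q-1}$ to
(\ref{lower}). Fix $\delta$ so small that
$\sum_{A_1}g\ge cR^{Q-1}/2$. Then (\ref{upper}) shows that
$|A_1|\ge4\eta R^Q$ for some constant $\eta$. By (\ref{HL}), we have
$|\{g^*>T/R\}|\le CR^Q/T$. Fix $T\ge\delta$ so large that the set
\[A_2=\{v\in A_1\mid g^*(v)\le T/R\}\]
has at least $2\eta R^Q$ points. By lemma \ref{poincare}(2),
\begin{equation}\label{rholip}
\rho(v,w)\le CT\,d_\Gamma(v,w)/R\qquad\text{for }v,w\in A_2 .
\end{equation}

\medskip\noindent
{\em Step 3: Removing the truncation.} Let $0<\sigma<\frac12$ and
assume $R\ge T/\sigma$. Suppose $v\in A_2$ and $\psi(v)<\sigma$. There
is an edge $vw$ with
\[\delta/R\le\rho(v,w)=g(v)\le T/R\le\sigma.\]
Both $\psi(v)$ and $\psi(w)$ are less than $2\sigma$, and one of them
is positive. So this edge, whose length is at least $\delta/R$, touches
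the shell
\[\Sigma=\{y\in M\mid 2-2\sigma\le d_M(o,y)\le2\}.\]
As $\delta/R\le\sigma$, we have
$\mu(\Sigma^{\delta/R})\le(2+\sigma)^Q-(2-3\sigma)^Q\le C\sigma$. By
lemma \ref{count}(1), the number of such vertices $v$ is at most
$2K(2R/\delta)^QC\sigma$. Fix $\sigma$ so that this is at most
$\eta R^Q$. Then the set
\[E_R=\{v\in A_2\mid\psi(v)\ge\sigma\}\]
has at least $\eta R^Q$ points, and $S_R=f_R(E_R)$ lies in $B_M(o,2)$.

For $v,w\in E_R$, we have
$d_M(f_R(v),f_R(w))\le4\le\frac2\sigma(\psi(v)+\psi(w))$, and therefore
$d_M(f_R(v),f_R(w))\le\frac2\sigma\rho(v,w)$. With (\ref{rholip}), this
gives a constant $L$ such that
\begin{equation}\label{flip}
d_M(f_R(v),f_R(w))\le L\,d_\Gamma(v,w)/R\qquad\text{for }v,w\in E_R .
\end{equation}
Moreover, each vertex of $E_R$ is an endpoint of an edge of length at
least $\delta/R$. By lemma \ref{count}(1),
$\eta R^Q\le2K(2R/\delta)^Q\mu(S_R^{\delta/R})$. The powers of $R$
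cancel, and so
\begin{equation}\label{vol}
\mu(S_R^{\delta/R})\ge c_0>0 .
\end{equation}

\medskip\noindent
{\em Step 4: The limit.} By theorem \ref{cone}, there are maps
$\iota_R$ from $B_\Gamma(o,3R)$ into a fixed compact subset of $N$ such
that
\[\sup_{v,w}\,\bigl|d_\infty(\iota_R(v),\iota_R(w))-d_\Gamma(v,w)/R\bigr|
\ra0 .\]
Along a subsequence, the sets $\{(\iota_R(v),f_R(v))\mid v\in E_R\}$
converge in the Hausdorff metric to a compact subset of $N\times M$. By
(\ref{flip}), any two points $(x,y)$ and $(x',y')$ of the limit satisfy
$d_M(y,y')\le Ld_\infty(x,x')$. The limit is therefore the graph of a
Lipschitz map $f$ on a compact set $U\subset N$, and $S_R$ converges to
$f(U)$. For each $\epsilon>0$, the set $f(U)^\epsilon$ contains
$S_R^{\delta/R}$ when $R$ is far enough along the subsequence. By
(\ref{vol}), $\mu(f(U)^\epsilon)\ge c_0$. Since $f(U)$ is compact,
$\mu(f(U))\ge c_0$. \done

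\begin{Cor}\label{main}
Let $\Gamma$ be an infinite, finitely generated, amenable group which
is sparse over a Carnot group $M$ of Hausdorff dimension $P\ge2$. Then
$\Gamma$ has polynomial growth of degree at most $P$. If the degree
equals $P$, its asymptotic cone is isomorphic to $M$.
\end{Cor}

\pf The first statement is proposition \ref{growth}. For the second,
pass to a torsion free nilpotent subgroup of finite index, which is
sparse over $M$ by lemma \ref{compose}. Then apply theorem \ref{rect}
and corollary \ref{iso}. \done

\noindent
{\em Proof of theorem \ref{thmB}:} By lemma \ref{packing} or lemma
\ref{hyperbolic}, $\Gamma$ is sparse over $M$. So corollary \ref{main}
applies. \done

\section{Maps of bounded multiplicity}

This section contains the proof of theorem \ref{thmC}. We first suppose
that $Z$ is finite. The constants $C,C_1,C_2,\dots$ depend only on $A$,
$Q$, $d$ and $\alpha$.

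For $i\in\Z$, let $Z_i$ be a maximal $2^i$-separated subset of $Z$. For
$z\in Z_i$, set
\[\phi_{i,z}(x)=\max\bigl(0,\min(1,\,2-2^{-i}\rho(x,z))\bigr).\]
This equals $1$ when $\rho(x,z)\le2^i$ and $0$ when
$\rho(x,z)\ge2^{i+1}$. Given coefficients $\xi_{i,z}\in[0,1]^d$, put
\[\zeta_i=2^{i\alpha}\sum_{z\in Z_i}\phi_{i,z}\,\xi_{i,z}.\]
At each point at most $2^QA$ terms are nonzero. Hence
$|\zeta_i|\le C2^{i\alpha}$, and $\zeta_i$ is
$C2^{i(\alpha-1)}$-Lipschitz. Summing geometric series, we obtain, for
any choice of coefficients,
\begin{equation}\label{holder}
\sum_{i\le j}|\zeta_i(x)|\le C_12^{j\alpha}
\quad\text{and}\quad
\sum_{i\in\Z}|\zeta_i(x)-\zeta_i(x')|\le C_1\rho(x,x')^\alpha .
\end{equation}
Fix $j_0$ with $2^{j_0}>\diam Z$. For $j\le j_0$, let
\[f_j=\sum_{i=j-2}^{j_0-3}\zeta_i ,\]
so that $f_{j_0}=0$.

We will choose the coefficients $m$ levels at a time, from coarse
scales to fine ones. Set
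\[\beta=\alpha d-Q>0,\qquad\Lambda=2^m,\qquad
\epsilon=\Lambda^{-\beta/d}.\]
Fix an integer $K\ge2$ with $K\beta>2d$. The integer $m$ will be chosen
large in terms of $K$ and the other constants. Let $\mathscr D_j$ be a
grid partition of $\R^d$ into half-open cubes of side
$\epsilon2^{j\alpha}$. We say that $f_j$ is {\em good} if each cube of
$\mathscr D_j$ contains $f_j(x)$ for fewer than $K$ points $x\in Z_j$.
Since $Z_{j_0}$ is a single point, $f_{j_0}$ is good.

\begin{Lem}\label{step}
If $m$ is large enough, depending only on $A$, $Q$, $d$, $\alpha$ and
$K$, the following holds. Whenever $f_{j+m}$ is good, the coefficients
$\xi_{i,z}$ with $j-2\le i\le j+m-3$ can be chosen so that $f_j$ is
good.
\end{Lem}

\pf Write $r=2^j$. Choose these coefficients independently and
uniformly in $[0,1]^d$. By (\ref{holder}),
$|f_j-f_{j+m}|\le C_1(\Lambda r)^\alpha$. So the only points of $Z_j$
which $f_j$ can send into a cube $D\in\mathscr D_j$ are those of the
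nonrandom set
\[S_D=\{x\in Z_j\mid\dist(f_{j+m}(x),D)\le C_1(\Lambda r)^\alpha\}.\]
Let $\mathcal B_D$ be the event that $f_j$ sends at least $K$ points of
$S_D$ into $D$. We must avoid all of these events. Only finitely many
of the sets $S_D$ are nonempty.

First, we bound $|S_D|$. Each $x\in S_D$ is within $\Lambda r$ of some
$z\in Z_{j+m}$, and then
$\dist(f_{j+m}(z),D)\le2C_1(\Lambda r)^\alpha$. This neighborhood of
$D$ meets at most $C\epsilon^{-d}$ cubes of $\mathscr D_{j+m}$. Since
$f_{j+m}$ is good, there are at most $CK\epsilon^{-d}$ such $z$. Each
is within $\Lambda r$ of at most $A\Lambda^Q$ points of $Z_j$. Thus
\begin{equation}\label{SD}
|S_D|\le CK\epsilon^{-d}\Lambda^Q=CK\Lambda^{\alpha d}.
\end{equation}

Second, we bound the probability that given distinct points
$x_1,\dots,x_K$ of $S_D$ are all sent into $D$. Let
\[\delta_l=\min\bigl(\Lambda r,\,\rho(x_l,x_1),\dots,
\rho(x_l,x_{l-1})\bigr),\]
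so that $r\le\delta_l\le\Lambda r$. Let $i_l$ be the largest integer in
$[j-2,\,j+m-3]$ with $3\cdot2^{i_l}\le\delta_l$. It exists, and
$2^{i_l}\ge\delta_l/8$. Pick $z_l\in Z_{i_l}$ within $2^{i_l}$ of
$x_l$. The function $\phi_{i_l,z_l}$ equals $1$ at $x_l$ and vanishes
at $x_1,\dots,x_{l-1}$. In particular, the pairs $(i_l,z_l)$ are
distinct. Write $\xi^l=\xi_{i_l,z_l}$, and condition on all
coefficients other than $\xi^1,\dots,\xi^K$. Then $f_j(x_l)$ is the sum
of $2^{i_l\alpha}\xi^l$ and a function of $\xi^1,\dots,\xi^{l-1}$.
Integrating over $\xi^K$, then $\xi^{K-1}$, and so on, we find that
\begin{equation}\label{tuple}
\Pr\bigl(f_j(x_1),\dots,f_j(x_K)\in D\bigr)\le
\prod_{l=1}^K\Bigl(\frac{\epsilon r^\alpha}{2^{i_l\alpha}}\Bigr)^d
\le\prod_{l=1}^K(8\epsilon)^d\Bigl(\frac r{\delta_l}\Bigr)^{\alpha d}.
\end{equation}

Third, we sum over the points. Because $\alpha d>Q$, each $x'\in Z_j$
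satisfies
\[\sum_{x\in Z_j\setminus\{x'\}}\Bigl(\frac r{\rho(x,x')}\Bigr)^{\alpha d}
\le\sum_{n\ge0}A2^{(n+1)Q}2^{-n\alpha d}\le C .\]
So, with $x_1,\dots,x_{l-1}$ fixed, (\ref{SD}) gives
\[\sum_{x_l}\Bigl(\frac r{\delta_l}\Bigr)^{\alpha d}\le
|S_D|\Lambda^{-\alpha d}+C(l-1)\le CK .\]
Summing (\ref{tuple}) over $x_K$, then $x_{K-1}$, and so on, yields
\[\Pr(\mathcal B_D)\le(C_2K\epsilon^d)^K=(C_2K)^K\Lambda^{-K\beta}.\]

Last, we bound the dependence among the events. The event
$\mathcal B_D$ is determined by those random coefficients $\xi_{i,z}$
for which $\phi_{i,z}$ is nonzero somewhere on $S_D$. If $\mathcal B_D$
and $\mathcal B_{D'}$ share such a coefficient, there are $x\in S_D$
and $x'\in S_{D'}$ with $\rho(x,x')\le2^{i+2}\le\Lambda r$. Then
$\dist(D,D')\le3C_1(\Lambda r)^\alpha$. For a given $D$, the number of
such cubes $D'$, including $D$ itself, is at most
$C_3(\Lambda^\alpha/\epsilon)^d\le C_3\Lambda^{2d}$.

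The Lov\'asz local lemma (\cite{AS}, chapter 5) states that finitely
many events can be avoided simultaneously if each has probability at
most $p$, each is mutually independent of all but at most $n$ of the
others, and $\mathrm{e}\,p(n+1)\le1$. It therefore suffices that
\[\mathrm{e}\,C_3(C_2K)^K\Lambda^{2d-K\beta}\le1 .\]
Since $K\beta>2d$, this holds for large $m$. \done

\noindent
{\em Proof of theorem \ref{thmC}:} Let $Z$ be finite. By lemma
\ref{step} and induction, we can choose the coefficients so that $f_j$
is good for every $j$ in $J=\{j_0,j_0-m,j_0-2m,\dots\}$. Let
$f=\sum_{i\le j_0-3}\zeta_i$. By (\ref{holder}), $f$ satisfies the
H\"older estimate, and $|f-f_j|\le C_12^{j\alpha}$.

Let $W$ be an $r$-separated set with at least two points, and suppose
$f(W)$ lies in a ball of radius $r^\alpha$ about $y$. Then $r<2^{j_0}$,
so there is $j\in J$ with $2^j\le r/2<\Lambda2^j$. Each $x\in W$ is at
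distance less than $2^j$ from some $z(x)\in Z_j$, and the points $z(x)$
are distinct. Moreover,
\[|f_j(z(x))-y|\le r^\alpha+2C_12^{j\alpha}\le
(2\Lambda+2C_1)2^{j\alpha}.\]
Thus the points $f_j(z(x))$ lie in boundedly many cubes of
$\mathscr D_j$. Since $f_j$ is good, $|W|$ is bounded in terms of $A$,
$Q$, $d$ and $\alpha$.

If $Z$ is infinite, exhaust it by finite sets, and translate the
corresponding maps so that they vanish at a fixed base point. A
subsequence converges pointwise. Both conclusions pass to the limit,
the second because the ball in it is open. \done

\section{Packings and symmetric spaces}

It remains to convert maps into packings.

\begin{Lem}\label{grid}
Let $d\ge3$. An infinite connected graph $G$ with an injective
Lipschitz map to $\Z^d$ is quasi-isometric to the tangency graph of a
packing of congruent balls in $\R^d$.
\end{Lem}

\pf Identify the vertices with their images. Let $L$ bound the lengths
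of the edges, and fix an integer $m>2L+2$. Choose $p:\Z^d\ra\R^d$ so
that $p(x)-x$ is $m\Z^d$-periodic and has length at most $1/4$, and so
that any four distinct lattice points at mutual distances less than $m$
have affinely independent images. A generic choice will do. Indeed,
such points are distinct modulo $m$, and up to translation by $m\Z^d$
there are only finitely many quadruples.

For an edge $e=vw$, let $\sigma_e$ be the segment from $p(v)$ to
$p(w)$. Suppose $e$ and $e'$ have no common vertex and
$\dist(\sigma_e,\sigma_{e'})\le1$. Their four endpoints are at mutual
distances less than $m$, so the segments are disjoint. Again there are
finitely many configurations up to translation. Hence there is
$\kappa>0$ such that $\dist(\sigma_e,\sigma_{e'})\ge\kappa$ whenever
$e$ and $e'$ have no common vertex.

Fix $\lambda>0$ with $\lambda(\sqrt d+1)<\kappa$. Let $W_e$ be the set
of $x\in\lambda\Z^d$ for which the cube $x+[-\lambda/2,\lambda/2]^d$
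meets $\sigma_e$, and let $W=\bigcup_eW_e$. The tangency graph of the
balls of radius $\lambda/2$ centered on $W$ is the subgraph which $W$
induces in the grid $\lambda\Z^d$. Each $W_e$ is connected in this
graph and has bounded size. If $e$ and $e'$ share a vertex, then $W_e$
meets $W_{e'}$. If they do not, then $W_e$ and $W_{e'}$ are disjoint
and no grid edge joins them. It follows that sending each $x\in W$ to
an endpoint of an edge $e$ with $x\in W_e$ is a quasi-isometry to $G$.
\done

\noindent
{\em Proof of theorem \ref{thmA}:} If (1) or (2) holds, then $\Gamma$
is sparse over $\R^d$ by lemmas \ref{packing}, \ref{hyperbolic} and
\ref{compose}. Corollary \ref{main} then gives (4), since a group of
polynomial growth with asymptotic cone $\R^d$ is virtually $\Z^d$.

Assume (4). We claim there is a regular map from $\Gamma$ to $\R^d$.
This is clear if $\Gamma$ is virtually $\Z^d$. If $\Gamma$ has degree
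of growth $Q<d$, its word metric satisfies the hypothesis of theorem
\ref{thmC}, and the map given by that theorem is regular (take $r=1$).
Rounding the coordinates gives a Lipschitz map $\phi:\Gamma\ra\Z^d$
which is at most $n$-to-one for some $n$. Label the points $v$ of each
fiber with distinct numbers $i(v)\in\{0,\dots,n-1\}$. The map
$v\mapsto n\phi(v)+(i(v),0,\dots,0)$ is injective and Lipschitz. This
proves (3).

Next, (3) implies (2), since $\R^d$ is a horosphere in $\Hy^{d+1}_\R$.
When $d\ge3$, (3) implies (1) by lemma \ref{grid}. When $d=2$, (4)
implies (1) directly, as $\Gamma$ is then quasi-isometric to $\Z$ or
$\Z^2$. So the four conditions are equivalent.

Finally, suppose every finite subgraph of some Cayley graph of $\Gamma$
is contained in a tangency graph in $\R^d$. The constant in lemma
\ref{packing} is the same for all of these subgraphs. Hence $\Gamma$ is
sparse over $\R^d$, and (4) holds. \done

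\noindent
{\em Proof of theorem \ref{thmD}:} Write $X=X_N$ and $Y=X_M$, and let
$\Gamma$ be a lattice in $N$. The map $\gamma\mapsto(\gamma,1)$ from
$\Gamma$ to $X$ is regular. So a regular map from $X$ to $Y$ gives one
from $\Gamma$ to $X_M$. The group $\Gamma$ has degree of growth $Q(X)$
and asymptotic cone $N$. If $Q(X)\ge Q(Y)\ge2$, theorem \ref{thmB}
shows that $N$ is isomorphic to $M$. This proves (1), and with it the
necessity of the condition in (2).

Now suppose $Q(X)<d$. For $j\in\Z$, let $V_j$ be a maximal
$2^j$-separated subset of $N$. The points $(x,2^j)$ with $x\in V_j$
form a separated net in $X$. Joining nearby points gives a bounded
degree graph quasi-isometric to $X$. Apply theorem \ref{thmC} to
$\bigcup_jV_j$ with the metric $d_N$, and define
\[\phi(x,2^j)=(f(x),2^{j\alpha})\in\R^d\times(0,\infty)=\Hy^{d+1}_\R .\]
If $(x,2^j)$ and $(x',2^{j'})$ are adjacent, then $|j-j'|\le C$ and
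$d_N(x,x')\le C2^j$. Hence $|f(x)-f(x')|\le C'2^{j\alpha}$, and $\phi$
is Lipschitz. A hyperbolic unit ball meets boundedly many of the levels
$\R^d\times\{2^{j\alpha}\}$, each in a set of Euclidean diameter at
most $C2^{j\alpha}$. By theorem \ref{thmC}, such a set contains $f(x)$
for boundedly many $x\in V_j$. Thus $\phi$ is regular. \done

We close by showing that the problem of Benjamini and Curien does
require a restriction on the dimension, even if one insists on the
Cayley graph itself. The proof adapts a familiar Gram matrix
construction for finite graphs (see \cite{FM}).

\begin{Pro}\label{exact}
Every Cayley graph of an infinite group of polynomial growth is the
tangency graph of a packing of congruent balls in some Euclidean space.
\end{Pro}

\pf Let $\Delta$ be the degree of the graph. By theorem \ref{thmA},
there is a regular map $\phi$ to some $\R^d$. Scale it so that
$|\phi(v)-\phi(w)|^2\le1/\Delta$ on edges. For each edge $e=vw$ and
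each vertex $v$, let
\[a_e=\tfrac12\bigl(1/\Delta+|\phi(v)-\phi(w)|^2\bigr),\qquad
a_v=1-\sum_{e\ni v}a_e\ge0 .\]
Color the vertices and edges so that, whenever
$|\phi(v)-\phi(w)|\le2$, distinct members of the set consisting of $v$,
$w$ and the edges at them have distinct colors. Since $\phi$ is
regular, a greedy choice uses finitely many colors. Take an orthonormal
basis indexed by the colors, write $\mathbf b_v$ and $\mathbf b_e$ for
the vectors corresponding to the colors of $v$ and $e$, and form the
unit vectors
\[\chi(v)=\sqrt{a_v}\,\mathbf b_v+\sum_{e\ni v}\sqrt{a_e}\,\mathbf b_e.\]
Suppose $v\ne w$ and $|\phi(v)-\phi(w)|\le2$. Then
$\langle\chi(v),\chi(w)\rangle$ equals $a_{vw}$ if $vw$ is an edge and
$0$ if it is not. So the squared distance from $(\phi(v),\chi(v))$ to
$(\phi(w),\chi(w))$ is exactly $2-1/\Delta$ for adjacent vertices, and
it is at least $2$ for all other pairs. The balls of diameter
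$\sqrt{2-1/\Delta}$ about these points form the desired packing. \done

\noindent
{\em Remark:} For the Heisenberg group, we have shown that the least
dimension of a packing is exactly five if the graph may be changed by a
quasi-isometry. For a fixed Cayley graph, we have shown that it is
finite and at least five, but we have not determined it. Likewise, the
maps constructed in theorem \ref{thmD} need not be coarse embeddings,
and we do not decide whether $\Hy^2_\C$ embeds coarsely in $\Hy^6_\R$.

\begin{thebibliography}{99}

\bibitem{AS} N. Alon and J. Spencer, {\em The probabilistic method},
Wiley, 1992.

\bibitem{Assouad} P. Assouad, Plongements lipschitziens dans $\R^n$,
{\em Bull. Soc. Math. France} 111 (1983).

\bibitem{BC} I. Benjamini and N. Curien, On limits of graphs sphere
packed in Euclidean space and applications, {\em European J. Combin.}
32 (2011).

\bibitem{BS} I. Benjamini and O. Schramm, Lack of sphere packing of
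graphs via nonlinear potential theory, {\em J. Topol. Anal.} 5 (2013).

\bibitem{BST} I. Benjamini, O. Schramm and \'A. Tim\'ar, On the
separation profile of infinite graphs, {\em Groups Geom. Dyn.} 6
(2012).

\bibitem{Berman} S. Berman, Local nondeterminism and local times of
Gaussian processes, {\em Indiana Univ. Math. J.} 23 (1973).

\bibitem{CP} D. B. Cohen and M. Pengitore, Translation-like actions of
nilpotent groups, arXiv:1704.06999.

\bibitem{CSC} T. Coulhon and L. Saloff-Coste, Isop\'erim\'etrie pour
les groupes et les vari\'et\'es, {\em Rev. Mat. Iberoam.} 9 (1993).

\bibitem{DS} G. David and S. Semmes, {\em Fractured fractals and broken
dreams}, Oxford University Press, 1997.

\bibitem{FM} P. Frankl and H. Maehara, On the contact dimensions of
graphs, {\em Discrete Comput. Geom.} 3 (1988).

\bibitem{Gromov} M. Gromov, Groups of polynomial growth and expanding
maps, {\em Publ. Math. IH\'ES} 53 (1981).

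\bibitem{GKL} A. Gupta, R. Krauthgamer and J. R. Lee, Bounded
geometries, fractals, and low-distortion embeddings, {\em Proc. 44th
FOCS}, 2003.

\bibitem{HK} P. Haj{\l}asz and P. Koskela, Sobolev met Poincar\'e,
{\em Mem. Amer. Math. Soc.} 145 (2000).

\bibitem{HMT} D. Hume, J. M. Mackay and R. Tessera, Poincar\'e profiles
of groups, {\em Rev. Mat. Iberoam.} 36 (2020).

\bibitem{KL} R. Krauthgamer and J. R. Lee, The intrinsic dimensionality
of graphs, {\em Combinatorica} 27 (2007).

\bibitem{Lee} J. R. Lee, Discrete uniformizing metrics on
distributional limits of sphere packings, {\em Geom. Funct. Anal.} 28
(2018).

\bibitem{Magnani} V. Magnani, Differentiability and area formula on
stratified Lie groups, {\em Houston J. Math.} 27 (2001).

\bibitem{MTTV} G. Miller, S.-H. Teng, W. Thurston and S. Vavasis,
Separators for sphere-packings and nearest neighbor graphs,
{\em J. ACM} 44 (1997).

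\bibitem{NN} A. Naor and O. Neiman, Assouad's theorem with dimension
independent of the snowflaking, {\em Rev. Mat. Iberoam.} 28 (2012).

\bibitem{PansuCone} P. Pansu, Croissance des boules et des
g\'eod\'esiques ferm\'ees dans les nilvari\'et\'es, {\em Ergodic Theory
Dynam. Systems} 3 (1983).

\bibitem{Pansu} P. Pansu, M\'etriques de Carnot-Carath\'eodory et
quasiisom\'etries des espaces sym\'etriques de rang un, {\em Ann. of
Math.} 129 (1989).

\bibitem{PansuLS} P. Pansu, Large scale conformal maps, {\em Ann. Sci.
\'Ec. Norm. Sup\'er.} 54 (2021).

\bibitem{Pauls} S. D. Pauls, A notion of rectifiability modeled on
Carnot groups, {\em Indiana Univ. Math. J.} 53 (2004).

\bibitem{Schramm} O. Schramm, Transboundary extremal length,
{\em J. Anal. Math.} 66 (1995).

\bibitem{Tessera} R. Tessera, preprint on coarse embeddings of amenable
groups in hyperbolic groups, arXiv, 2020.

\end{thebibliography}

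\end{document}
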